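\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]

\newcommand{\C}{\mathbb{C}}
\newcommand{\CR}{\hat{\mathbb{C}}}
\newcommand{\CS}{\mathbb{C}^*}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title[Maps with the same escaping set]{Transcendental self-maps of the plane and the punctured plane with the same escaping set}
\author{Claude}
\date{Autonomous unpublished manuscript}

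\begin{abstract}
Let $f$ be a transcendental entire function, or a transcendental self-map of $\CS$, of bounded type, and let $g$ be any transcendental self-map of the same surface. We prove that $f$ and $g$ have the same escaping set if and only if they have iterates $F$ and $G$ with $F\circ G=F\circ F$ and $G\circ F=G\circ G$. It is enough that the two sets agree near one point of the Julia set. The same equations characterise rational maps with a common measure of maximal entropy. We also show that holomorphic maps between escaping sets of maps of bounded type come from the dynamics, and we obtain a functional equation for every transcendental map that shares its Julia set with a hyperbolic one.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be the plane $\C$ or the punctured plane $\CS$. A holomorphic map $f:S\to S$ is a \textit{transcendental self-map} of $S$ if each point of $\CR\setminus S$ is an essential singularity of $f$. Its \textit{Fatou set} is the largest open set on which the iterates $f^n$ form a normal family, and its \textit{Julia set} $J(f)$ is the rest of $S$. To treat the two surfaces together, we define the \textit{height} of $z\in S$ by
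$$
\ell(z):=\log^+|z|\ \mbox{ if } S=\C,\qquad \ell(z):=\bigl|\log|z|\bigr|\ \mbox{ if } S=\CS.
$$
The \textit{escaping set} of $f$ is then
$$
I(f):=\{z\in S\ :\ \ell(f^n(z))\to+\infty \mbox{ as } n\to\infty\}.
$$
Eremenko \cite{Ere89} proved that $I(f)\neq\emptyset$ and $J(f)=\partial I(f)$ when $S=\C$, and Mart\'i-Pete \cite{Mar18} proved the same when $S=\CS$. We say that $f$ has \textit{bounded type} if its critical and asymptotic values in $S$ have bounded height. These maps form the Eremenko--Lyubich class $\mathcal B$ and its counterpart $\mathcal B^*$ in $\CS$, which contain the exponential, sine and complex Arnol'd families. They satisfy $I(f)\subseteq J(f)$, see \cite{EL92,FM17}. A recent survey of the subject is \cite{BR25}.

The escaping set determines the Julia set, and it remains a non-trivial set when $J(f)=S$. In this paper we ask how much of $f$ can be recovered from it.

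For polynomials and rational maps, questions of this kind are classical. Polynomials with the same Julia set, and hence the same escaping set, were described by Baker and Eremenko \cite{BE87}, Beardon \cite{Bea92}, and Schmidt and Steinmetz \cite{SS95}. For rational maps other than Latt\`es, Chebyshev and power maps, the work of Levin \cite{Lev90} and of Levin and Przytycki \cite{LP97} shows that two maps have the same measure of maximal entropy exactly when they have iterates $F$ and $G$ such that
\begin{equation}
F\circ G=F\circ F\qquad\mbox{and}\qquad G\circ F=G\circ G;
\label{eq:LP}
\end{equation}
see \cite{Ye15,Pak20} for this formulation. Dujardin, Favre and Gauthier \cite{DFG23} proved local versions of these results.

For transcendental maps, the known results go in the opposite direction: they start from a functional equation and deduce that two Julia sets or escaping sets agree, see for example \cite{BH99,BRS16,KK26}. We know of no earlier general result that derives an equation from the sets. Our main theorem does this whenever one of the two maps has bounded type.

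\begin{thm}
Let $f$ and $g$ be transcendental self-maps of $S$, and suppose that $f$ has bounded type. Then the following are equivalent:
\begin{enumerate}
\item[a)] $I(f)=I(g)$;
\item[b)] $I(f)\cap U=I(g)\cap U$ for some open set $U$ that meets $J(f)$;
\item[c)] there are $m,n\geqslant1$ such that $F=f^m$ and $G=g^n$ satisfy \eqref{eq:LP}.
\end{enumerate}
\label{thm:main}
\end{thm}

There is no assumption on $g$, on the growth of $f$ or on the orbits of its singular values, and $J(f)$ may be the whole of $S$.

\begin{rmk}
Maps that satisfy \eqref{eq:LP} need not commute. Following a construction of Ye \cite{Ye15}, put $k(z)=z^2(1-z^2)$, so that $k\circ\sin=k\circ\cos$. Then $F=\sin\circ\,k$ and $G=\cos\circ\,k$ have bounded type and satisfy \eqref{eq:LP}, but $F\circ G\neq G\circ F$. An example in $\CS$ is $F(z)=\exp(z+1/z)$ and $G=1/F$.
\end{rmk}

Theorem \ref{thm:main} rests on a result about holomorphic maps between escaping sets, in which only an inclusion is assumed.

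\begin{thm}
Let $f$ and $g$ be transcendental self-maps of bounded type of $S$ and $S'$ respectively. Let $U\subseteq S$ be a domain that meets $J(f)$, and let $\varphi:U\to S'$ be a non-constant holomorphic map with $\varphi(I(f)\cap U)\subseteq I(g)$.
\begin{enumerate}
\item[i)] There are $x\in U$, $n,N\geqslant0$ and $r,s\geqslant1$ such that $p=f^n(x)$ is a repelling fixed point of $f^r$, and there is a conformal map $\psi$ defined near $p$ such that
$$
g^N\circ\varphi=\psi\circ f^n \mbox{ near } x,\qquad \psi\circ f^r=g^s\circ\psi \mbox{ near } p.
$$
\item[ii)] If $\varphi$ extends to a holomorphic map $S\to S'$, then there are $N\geqslant0$ and $r,s\geqslant1$ such that $u=g^N\circ\varphi$ satisfies $u\circ f^r=g^s\circ u$ on $S$. Moreover, $I(f)=\varphi^{-1}(I(g))$.
\end{enumerate}
\label{thm:local}
\end{thm}

Taking $\varphi=\id$, we see that $I(f)\subseteq I(g)$ implies $I(f)=I(g)$ for maps of bounded type. This fails for general $g$: the escaping set of $e^z/4$ lies in the half-plane $\{\re z\geqslant1\}$, which escapes under $z+1+e^{-z}$. Theorem \ref{thm:local} also contrasts with the quasiconformal theory. Rempe \cite{Rem09} showed that two maps in $\mathcal B$ from the same parameter space are always quasiconformally conjugate on the orbits that stay near infinity.

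Our method also applies to Julia sets. We call $f$ \textit{hyperbolic} if the closure of the union of the orbits of its singular values is a compact subset of the Fatou set.

\begin{thm}
Let $f$ and $g$ be transcendental self-maps of $S$, with $f$ hyperbolic. Suppose that $J(f)\cap U=J(g)\cap U\neq\emptyset$ for some open set $U$. Then $F\circ G=F\circ F$ for some iterates $F$ of $f$ and $G$ of $g$. If $g$ has bounded type, then also $I(f)=I(g)$.
\label{thm:julia}
\end{thm}

For the exponential family the equations can be solved.

\begin{cor}
Let $f(z)=\lambda e^z$, $\lambda\neq0$. A transcendental entire function $g$ satisfies $I(g)=I(f)$ if and only if $g^n=f^m+2\pi ik$ for some $m,n\geqslant1$ and $k\in\Z$. If $f$ is hyperbolic, this is also equivalent to $J(g)=J(f)$.
\label{cor:exp}
\end{cor}

We do not know whether Theorem \ref{thm:main} holds when neither map has bounded type, or whether hyperbolicity in Theorem \ref{thm:julia} can be weakened to $J(f)\neq S$.

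Like Levin and Przytycki, we magnify a symmetry at a repelling periodic point and show that the magnified maps must repeat. Two difficulties are new. The first is that $I(f)$ is not closed, so limits of symmetries need not be symmetries. We obtain uniform information from a construction of slowly escaping orbits, in the spirit of \cite{RS11} and \cite[Theorem 1.2]{Mar18}. The second is that Levin's finiteness theorem is not available. We replace it by a topological obstruction: a sequence of symmetries tending to the identity would produce a loop of points whose orbits stay near the essential singularities, and maps of bounded type have no such loops.

\vspace{10pt}
\noindent\textbf{Structure of the paper.} Section \ref{sec:bounded} collects the properties of maps of bounded type that we use. In Section \ref{sec:identity} we rule out symmetries close to the identity (Theorem \ref{thm:discrete}). Section \ref{sec:slow} contains the construction of slowly escaping orbits. Theorem \ref{thm:local} is proved in Section \ref{sec:local}, and the remaining results in Section \ref{sec:global}.

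\vspace{10pt}
\noindent\textbf{Notation.} We write $D(w,r)$ for the open disc with centre $w$ and radius $r$, and $B(w):=D(w,20)$. The letters $v$ and $w$ denote logarithmic coordinates, and the height of $w$ means $\ell(e^w)$. For $c>0$ we put
$$
X_c(f):=\{z\in S\ :\ \ell(f^n(z))\geqslant c \mbox{ for all } n\geqslant0\},
$$
which is closed and forward invariant. A set \textit{escapes uniformly} under $f$ if $\ell\circ f^n\to+\infty$ uniformly on it. A \textit{continuum} is a compact connected set with more than one point.

\section{Properties of maps of bounded type}
\label{sec:bounded}

We use the following standard facts about a transcendental self-map $f$ of $S$, see \cite{Ber93,Bha69,Mar18}. Repelling periodic points are dense in $J(f)$. The forward images of an open set that meets $J(f)$ cover $S$ with at most one exception, so $J(f)$ has no interior unless $J(f)=S$. Sets of bounded height have images of bounded height, so $I(f^n)=I(f)$. The function
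$$
L(s):=\max_{|z|=e^s}\log|f(z)|
$$
is convex, and $L(s)/s\to+\infty$ as $s\to+\infty$. If $S=\CS$, then on each circle $\{|z|=r\}$ of large height $s$ the function $\log|f|$ takes all values in $[-2s,2s]$; see \cite[Lemma 2.1]{Mar18}.

\begin{dfn}[Branches]
A \textit{$c$-branch of length $n$} of $f$ is a holomorphic map $\iota:D\to\C$, defined on a disc, such that $f^n\circ\exp\circ\,\iota=\exp$ and $\ell(f^j(e^{\iota(w)}))\geqslant c$ for all $w\in D$ and $0\leqslant j\leqslant n$.
\end{dfn}

A composition of $c$-branches is a $c$-branch, and a $c$-branch maps points of $\exp^{-1}X_c(f)$ to points of $\exp^{-1}X_c(f)$.

For the rest of this section $f$ has bounded type. We recall the logarithmic change of variable from \cite[Section 2]{EL92} and \cite[Section 3]{FM17}. Let $a_0>0$ be a strict upper bound for the heights of the singular values, and of $f(0)$ if $S=\C$. Let $H$ be a component of $\{w:\ell(e^w)>a_0\}$, which is a half-plane. Each component of $f^{-1}(\exp H)$, called a \textit{tract}, is a simply connected subset of $\CS$ on which $f$ is a universal covering of $\exp H$. Thus, if $f(e^v)=e^w$ with $w\in H$, there is a holomorphic map $\beta:H\to\C$ such that
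\begin{equation}
\beta(w)=v,\qquad f\circ\exp\circ\,\beta=\exp,\qquad \exp\circ\,\beta \mbox{ is injective}.
\label{eq:beta}
\end{equation}
By Koebe's theorem,
\begin{equation}
|\beta'(w)|\leqslant\frac{4\pi}{\ell(e^w)-a_0},\quad\mbox{ for } w\in H.
\label{eq:EL}
\end{equation}
No circle $\{|z|=r\}$ lies in a tract, so each contains a point where $\ell\circ f\leqslant a_0$. We can therefore fix $a=a(f)\geqslant a_0+400\pi$ with the following property:
\begin{equation}
\begin{array}{c}
\mbox{if } \ell(z)\geqslant a \mbox{ and } a\leqslant\ell(z')\leqslant\ell(z)+1, \mbox{ then}\\
|f(\zeta)|=|z'| \mbox{ for some } \zeta \mbox{ with } |\zeta|=|z|.
\end{array}
\label{eq:circle}
\end{equation}
If $c\geqslant a$, then a $c$-branch $\iota$ of length $n\geqslant1$ is a composition of $n$ maps as in \eqref{eq:beta}. Hence $\exp\circ\,\iota$ is injective and $|\iota'|\leqslant100^{-n}$.

\begin{lem}
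Let $c\geqslant a$.
\begin{enumerate}
\item[i)] If $f^n(e^v)=e^w$, $n\geqslant1$, and $\ell(f^j(e^v))\geqslant c+20$ for $0\leqslant j\leqslant n$, then there is a $c$-branch of length $n$ from $B(w)$ into $D(v,100^{1-n})$ that maps $w$ to $v$.
\item[ii)] If $v$ and $w$ have height at least $c+20$, then for all large $n$ there is a $c$-branch of length $n$ from $B(w)$ into $D(v,4)$. If $v=w$, we can take $n=1$.
\item[iii)] Given $R>20$, both statements hold with $D(w,R)$ in place of $B(w)$, provided that the height of $w$ is large enough in terms of $R$ and $c$.
\end{enumerate}
\label{lem:branches}
\end{lem}
\begin{proof}
For (i), compose the maps \eqref{eq:beta} along the orbit and use \eqref{eq:EL}.

For (ii), suppose first that $\ell(e^w)\leqslant\ell(e^v)+1$. By \eqref{eq:circle} there are $v'$ and $w'$ with $|v'-v|\leqslant\pi$, $|w'-w|\leqslant\pi$ and $f(e^{v'})=e^{w'}$. The map $\beta$ with $\beta(w')=v'$ sends $B(w)$ into $D(v',1/4)\subseteq D(v,4)$. In general, choose points $v=v_0,v_1,\dots,v_n=w$ of height at least $c+20$ whose heights increase by at most $1$ at each step, and compose the resulting branches.

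For (iii), note that by \eqref{eq:EL} the first map $\beta$ to be applied sends $D(w,R)$ onto a set of diameter less than $1/4$ if the height of $w$ is large.
\end{proof}

\begin{lem}
Let $c\geqslant a$ and let $W$ be a neighbourhood of a point $y\in X_{c+20}(f)$.
\begin{enumerate}
\item[i)] If $w$ has height at least $c+20$, then for all large $n$ there is a $c$-branch $\iota$ of length $n$ on $B(w)$ with $\exp\iota(B(w))\subseteq W$.
\item[ii)] The set $W\setminus\{y\}$ contains a repelling periodic point that belongs to $X_c(f)$.
\item[iii)] The set $X_{c+20}(f)$ has no interior.
\end{enumerate}
\label{lem:approx}
\end{lem}
\begin{proof}
Write $y=e^v$. By Lemma \ref{lem:branches} (i), there are $w_1$ of height at least $c+20$ and a $c$-branch $\iota_1:B(w_1)\to D(v,1)$ of positive length with $\exp\iota_1(B(w_1))\subseteq W$. Composing it with a branch $\kappa:B(w)\to D(w_1,4)$ from Lemma \ref{lem:branches} (ii) proves (i).

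If $w=v$, then $\iota_1\circ\kappa$ and $\iota_1\circ(\kappa+2\pi i)$ are contractions of $B(v)$ into $D(v,1)$. Their fixed points are distinct because $\iota_1$ is injective. This gives two repelling periodic points in $W\cap X_c(f)$, and proves (ii).

For (iii), apply (i) to a point $w$ with $\ell(f(e^w))\leqslant a_0$.
\end{proof}

The next lemma is the topological obstruction mentioned in the introduction.

\begin{lem}
Let $\chi:D\to S$ be a non-constant holomorphic map on a disc, and let $E\subseteq D$ be a continuum with $\chi(E)\subseteq X_{a+21}(f)$. Then $E$ does not separate the plane.
\label{lem:noloops}
\end{lem}
\begin{proof}
Suppose that $W$ is a bounded component of $\C\setminus E$, so $\overline W\subseteq D$. For $n\geqslant0$, the connected set $f^n(\chi(E))$ lies in a component $V$ of $\{\ell\circ f>a+20\}$, and $V$ is simply connected. The bounded open set $f^n(\chi(W))$ has its boundary in $V$. Since $\CR\setminus V$ is connected and contains $\infty$, it follows that $f^n(\chi(W))\subseteq V$. Hence the open set $f(\chi(W))$ lies in $X_{a+20}(f)$, contrary to Lemma \ref{lem:approx} (iii).
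\end{proof}

We also need many continua of escaping points. We find them in the fast escaping set, by the argument of \cite{RS05} and \cite[Theorem 1.5]{Mar18}.

\begin{lem}
Let $c\geqslant a$ and let $v$ have height at least $c+20$. Then $D(v,4)$ contains uncountably many disjoint continua $C$ such that $\exp C$ lies in $X_c(f)$ and escapes uniformly.
\label{lem:continua}
\end{lem}
\begin{proof}
Take $s_0\geqslant c+20$ so large that on $[s_0-1,+\infty)$ the function $L(s)-s$ is increasing and greater than $1$. Put $t_0=s_0+1$, $s_{j+1}=L(s_j)$ and $t_{j+1}=L(t_j)$, so that $s_j\to+\infty$ and $t_j\geqslant s_j+1$. Choose $v_j$ with $\re v_j=t_j$ and $\log|f(e^{v_j})|=t_{j+1}$. Choose a logarithm $w_j$ of $f(e^{v_j})$ with $|w_j-v_{j+1}|\leqslant\pi$, and let $\beta_j$ be the map \eqref{eq:beta} with $\beta_j(w_j)=v_j$.

Let $H_j=\{\re w\geqslant s_j\}$. The map $\beta_j$ is a homeomorphism of $H_{j+1}$ onto a closed connected set on which $\log|f\circ\exp|\geqslant L(s_j)$. This set contains $v_j$ and misses the strip $\{s_j-1\leqslant\re w<s_j\}$, so it lies in $H_j$. The two maps $\beta_j^\varepsilon=\beta_j+2\pi i\varepsilon$, $\varepsilon\in\{0,1\}$, have disjoint images by \eqref{eq:beta}, and both send $D(v_{j+1},7)$ into $D(v_j,7)$.

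For $(\varepsilon_j)\in\{0,1\}^\N$, the sets $\beta_0^{\varepsilon_0}\circ\dots\circ\beta_j^{\varepsilon_j}(H_{j+1})\cup\{\infty\}$ are therefore nested continua that meet $D(v_0,7)$. Their intersection joins $\overline{D(v_0,7)}$ to $\infty$, so it contains a continuum in $D(v_0,10)$. On this continuum $\ell\circ f^j\circ\exp\geqslant s_j$ for all $j$, and different sequences give disjoint continua. Finally, map them into $D(v,4)$ by Lemma \ref{lem:branches} (ii).
\end{proof}

\section{Maps close to the identity}
\label{sec:identity}

In this section $f$ and $g$ are maps of bounded type of $S$ and $S'$, and $c\geqslant a(f)$.

\begin{dfn}[Tame map]
A nowhere constant holomorphic map $\chi$ from an open subset of $S$ to $S'$ is \textit{$c$-tame} if the following holds. Whenever a continuum $C\subseteq X_c(f)$ in the domain of $\chi$ escapes uniformly under $f$, some iterate of $g$ maps $\chi(C)$ into $X_{a(g)+21}(g)$.
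\end{dfn}

\begin{thm}
Let $D\subseteq S$ be a disc and let $h_j:D\to S$ be holomorphic maps that converge locally uniformly to the identity. Suppose that one of the following holds:
\begin{enumerate}
\item[a)] $D$ meets $X_{c+20}(f)$, and for each $j$ there is $\chi_j:D\to S'$ such that $\chi_j$ and $\chi_j\circ h_j$ are both $c$-tame;
\item[b)] $D$ meets $J(f)$, $J(f)\neq S$, and $h_j(D\cap J(f))\subseteq J(f)$ for each $j$.
\end{enumerate}
Then $h_j=\id$ for all large $j$.
\label{thm:discrete}
\end{thm}

Fix $w_0$ of height at least $c+20$ and put $B=B(w_0)$. Let $\cS$ be the semigroup of $c$-branches of $f$ of positive length from $B$ into $D(w_0,4)$. It contains a branch $\iota_0$ of length $1$. The Koenigs function $\Phi$ of this contraction maps $B$ conformally onto a domain $\Delta\ni0$, and $\Phi\circ\iota_0=\Phi/\lambda$ with $|\lambda|>1$. From now on we identify $B$ with $\Delta$ by means of the coordinate $t=\Phi(w)$, so that $\iota_0(t)=t/\lambda$. The map $\Psi=\exp\circ\,\Phi^{-1}$ extends to an entire function with $\Psi(\lambda t)=f(\Psi(t))$.

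Our first lemma is a form of Sullivan's dichotomy between linear and non-linear repellers \cite{Sul87}. For related statements about rational maps, see \cite{EvS11,OS26}.

\begin{lem}
The numbers $\lambda^k\iota'(0)$, where $k\in\Z$ and $\iota\in\cS$, are dense in $\CS$.
\label{lem:dense}
\end{lem}
\begin{proof}
Let $\Lambda=\{\iota(0):\iota\in\cS\}$, a relatively compact subset of $\Delta$. We claim that no non-empty relatively open subset of $\Lambda$ lies in a smooth arc. Otherwise $\kappa(\Lambda)$ lies in a compact smooth arc $\gamma$ for some $\kappa\in\cS$, of the form $\iota\circ\iota_0^k$ with $k$ large. Given $R$, Lemma \ref{lem:branches} (iii) provides a $c$-branch $\eta:D(w,R)\to D(w_0,4)$, where $w$ has large height. By Lemma \ref{lem:branches} (ii), every disc of radius $4$ in $D(w,R)$ contains a point that $\eta$ maps to $\Lambda$, and that $\kappa\circ\eta$ therefore maps to $\gamma$. Now translate $w$ to $0$, normalise $\kappa\circ\eta$ by an affine map so that it fixes $0$ with derivative $1$, and let $R\to\infty$. The normalised maps tend to the identity by Koebe's distortion theorem, while the magnified copies of $\gamma$ tend to a subset of a line along a subsequence. This contradiction proves the claim.

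Let $\Gamma$ be the closure in $\CS$ of the set in the statement. For $\iota,\kappa\in\cS$,
$$
\lambda^k(\iota\circ\iota_0^k\circ\kappa)'(0)\to\iota'(0)\kappa'(0)\quad\mbox{ as } k\to\infty.
$$
So $\Gamma/\lambda^\Z$ is a closed subsemigroup of the compact group $\CS/\lambda^\Z$, and hence $\Gamma$ is a group. By the chain rule, $\iota'(\Lambda)\subseteq\Gamma$ for all $\iota\in\cS$.

Suppose that $\Gamma\neq\CS$. Then $\Gamma$ is locally contained in a smooth arc. By the claim, $\iota''$ vanishes on the infinite set $\Lambda$, so every $\iota\in\cS$ is affine. If $\iota$ has length $n$, write $\lambda^n\iota(t)=\alpha t+\tau$. Then $\Psi(\alpha t+\tau)=\Psi(t)$, and applying $f$ gives $\Psi(\alpha t+\lambda\tau)=\Psi(t)$. Thus $(\lambda-1)\tau=(\lambda-1)\lambda^n\iota(0)$ is a period of $\Psi$. The periods of the non-constant entire function $\Psi$ lie on a line through $0$, and multiplication by $\lambda$ maps periods to periods. Since $\Lambda\neq\{0\}$, it follows that $\lambda$ is real and $\Lambda$ lies on that line, contrary to the claim.
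\end{proof}

Let $\cH$ be a family of univalent maps between open subsets of $\Delta$. We call $\cH$ \textit{invariant} if $\kappa^{-1}\circ h\circ\iota$, on the set where it is defined, belongs to $\cH$ for all $h\in\cH$ and $\iota,\k3$
\end{document}

The draft above breaks off in Section 3. The complete paper follows.

\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]

\newcommand{\C}{\mathbb{C}}
\newcommand{\CR}{\hat{\mathbb{C}}}
\newcommand{\CS}{\mathbb{C}^*}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cS}{\mathcal{S}}
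\newcommand{\cH}{\mathcal{H}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title[Maps with the same escaping set]{Transcendental self-maps of the plane and the punctured plane with the same escaping set}

\begin{abstract}
Let $f$ be a transcendental entire function, or a transcendental self-map of $\CS$, of bounded type, and let $g$ be any transcendental self-map of the same surface. We prove that $f$ and $g$ have the same escaping set if and only if they have iterates $F$ and $G$ with $F\circ G=F\circ F$ and $G\circ F=G\circ G$. It is enough that the two sets agree near one point of the Julia set. The same equations characterise rational maps with a common measure of maximal entropy. We also show that holomorphic maps between escaping sets of maps of bounded type come from the dynamics, and we obtain a functional equation for every transcendental map that shares its Julia set with a hyperbolic one.
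\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be the plane $\C$ or the punctured plane $\CS$. A holomorphic map $f:S\to S$ is a \textit{transcendental self-map} of $S$ if each point of $\CR\setminus S$ is an essential singularity of $f$. Its \textit{Fatou set} is the largest open set on which the iterates $f^n$ form a normal family, and its \textit{Julia set} $J(f)$ is the rest of $S$. To treat the two surfaces together, we define the \textit{height} of $z\in S$ by
$$
\ell(z):=\log^+|z|\ \mbox{ if } S=\C,\qquad \ell(z):=\bigl|\log|z|\bigr|\ \mbox{ if } S=\CS.
$$
The \textit{escaping set} of $f$ is then
$$
I(f):=\{z\in S\ :\ \ell(f^n(z))\to+\infty \mbox{ as } n\to\infty\}.
$$
Eremenko \cite{Ere89} proved that $I(f)\neq\emptyset$ and $J(f)=\partial I(f)$ when $S=\C$, and Mart\'i-Pete \cite{Mar18} proved the same when $S=\CS$. We say that $f$ has \textit{bounded type} if its critical and asymptotic values in $S$ have bounded height. These maps form the Eremenko--Lyubich class $\mathcal B$ and its counterpart $\mathcal B^*$ in $\CS$, which contain the exponential, sine and complex Arnol'd families. They satisfy $I(f)\subseteq J(f)$, see \cite{EL92,FM17}. A recent survey of the subject is \cite{BR25}.

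The escaping set determines the Julia set, and it remains a non-trivial set when $J(f)=S$. In this paper we ask how much of $f$ can be recovered from it.

For polynomials and rational maps, questions of this kind are classical. Polynomials with the same Julia set, and hence the same escaping set, were described by Baker and Eremenko \cite{BE87}, Beardon \cite{Bea92}, and Schmidt and Steinmetz \cite{SS95}. For rational maps other than Latt\`es, Chebyshev and power maps, the work of Levin \cite{Lev90} and of Levin and Przytycki \cite{LP97} shows that two maps have the same measure of maximal entropy exactly when they have iterates $F$ and $G$ such that
\begin{equation}
F\circ G=F\circ F\qquad\mbox{and}\qquad G\circ F=G\circ G;
\label{eq:LP}
\end{equation}
see \cite{Ye15,Pak20} for this formulation. Dujardin, Favre and Gauthier \cite{DFG23} proved local versions of these results.

For transcendental maps, the known results go in the opposite direction: they start from a functional equation and deduce that two Julia sets or escaping sets agree, see for example \cite{BH99,BRS16,KK26}. We know of no earlier general result that derives an equation from the sets. Our main theorem does this whenever one of the two maps has bounded type.

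\begin{thm}
Let $f$ and $g$ be transcendental self-maps of $S$, and suppose that $f$ has bounded type. Then the following are equivalent:
\begin{enumerate}
\item[a)] $I(f)=I(g)$;
\item[b)] $I(f)\cap U=I(g)\cap U$ for some open set $U$ that meets $J(f)$;
\item[c)] there are $m,n\geqslant1$ such that $F=f^m$ and $G=g^n$ satisfy \eqref{eq:LP}.
\end{enumerate}
\label{thm:main}
\end{thm}

There is no assumption on $g$, on the growth of $f$ or on the orbits of its singular values, and $J(f)$ may be the whole of $S$.

\begin{rmk}
Maps that satisfy \eqref{eq:LP} need not commute. Following a construction of Ye \cite{Ye15}, put $k(z)=z^2(1-z^2)$, so that $k\circ\sin=k\circ\cos$. Then $F=\sin\circ\,k$ and $G=\cos\circ\,k$ have bounded type and satisfy \eqref{eq:LP}, but $F\circ G\neq G\circ F$. An example in $\CS$ is $F(z)=\exp(z+1/z)$ and $G=1/F$.
\end{rmk}

Theorem \ref{thm:main} rests on a result about holomorphic maps between escaping sets, in which only an inclusion is assumed.

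\begin{thm}
Let $f$ and $g$ be transcendental self-maps of bounded type of $S$ and $S'$ respectively. Let $U\subseteq S$ be a domain that meets $J(f)$, and let $\varphi:U\to S'$ be a non-constant holomorphic map with $\varphi(I(f)\cap U)\subseteq I(g)$.
\begin{enumerate}
\item[i)] There are $x\in U$, $n,N\geqslant0$ and $r,s\geqslant1$ such that $p=f^n(x)$ is a repelling fixed point of $f^r$, and there is a conformal map $\psi$ defined near $p$ such that
$$
g^N\circ\varphi=\psi\circ f^n \mbox{ near } x,\qquad \psi\circ f^r=g^s\circ\psi \mbox{ near } p.
$$
\item[ii)] If $\varphi$ extends to a holomorphic map $S\to S'$, then there are $N\geqslant0$ and $r,s\geqslant1$ such that $u=g^N\circ\varphi$ satisfies $u\circ f^r=g^s\circ u$ on $S$. Moreover, $I(f)=\varphi^{-1}(I(g))$.
\end{enumerate}
\label{thm:local}
\end{thm}

Taking $\varphi=\id$, we see that $I(f)\subseteq I(g)$ implies $I(f)=I(g)$ for maps of bounded type. This fails for general $g$: the escaping set of $e^z/4$ lies in the half-plane $\{\re z\geqslant1\}$, which escapes under $z+1+e^{-z}$. Theorem \ref{thm:local} also contrasts with the quasiconformal theory. Rempe \cite{Rem09} showed that two maps in $\mathcal B$ from the same parameter space are always quasiconformally conjugate on the orbits that stay near infinity.

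Our method also applies to Julia sets. We call $f$ \textit{hyperbolic} if the closure of the union of the orbits of its singular values is a compact subset of the Fatou set.

\begin{thm}
Let $f$ and $g$ be transcendental self-maps of $S$, with $f$ hyperbolic. Suppose that $J(f)\cap U=J(g)\cap U\neq\emptyset$ for some open set $U$. Then $F\circ G=F\circ F$ for some iterates $F$ of $f$ and $G$ of $g$. If $g$ has bounded type, then also $I(f)=I(g)$.
\label{thm:julia}
\end{thm}

For the exponential family the equations can be solved.

\begin{cor}
Let $f(z)=\lambda e^z$, $\lambda\neq0$. A transcendental entire function $g$ satisfies $I(g)=I(f)$ if and only if $g^n=f^m+2\pi ik$ for some $m,n\geqslant1$ and $k\in\Z$. If $f$ is hyperbolic, this is also equivalent to $J(g)=J(f)$.
\label{cor:exp}
\end{cor}

We do not know whether Theorem \ref{thm:main} holds when neither map has bounded type, or whether hyperbolicity in Theorem \ref{thm:julia} can be weakened to bounded type and $J(f)\neq S$.

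Like Levin and Przytycki, we magnify a symmetry at a repelling periodic point and show that the magnified maps must repeat. Two difficulties are new. The first is that $I(f)$ is not closed, so limits of symmetries need not be symmetries. We obtain uniform information from a construction of slowly escaping orbits, in the spirit of \cite{RS11} and \cite[Theorem 1.2]{Mar18}. The second is that Levin's finiteness theorem is not available. We replace it by a topological obstruction: a sequence of symmetries tending to the identity would produce a loop of points whose orbits stay near the essential singularities, and maps of bounded type have no such loops.

\vspace{10pt}
\noindent\textbf{Structure of the paper.} Section \ref{sec:bounded} collects the properties of maps of bounded type that we use. In Section \ref{sec:identity} we rule out symmetries close to the identity (Theorem \ref{thm:discrete}). Section \ref{sec:slow} contains the construction of slowly escaping orbits. Theorem \ref{thm:local} is proved in Section \ref{sec:local}, and the remaining results in Section \ref{sec:global}.

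\vspace{10pt}
\noindent\textbf{Notation.} We write $D(w,r)$ for the open disc with centre $w$ and radius $r$, and $B(w):=D(w,20)$. The letters $v$ and $w$ denote logarithmic coordinates, and the height of $w$ means $\ell(e^w)$. For $c>0$ we put
$$
X_c(f):=\{z\in S\ :\ \ell(f^n(z))\geqslant c \mbox{ for all } n\geqslant0\},
$$
which is closed and forward invariant. A set \textit{escapes uniformly} under $f$ if $\ell\circ f^n\to+\infty$ uniformly on it. A \textit{continuum} is a compact connected set with more than one point.

\section{Properties of maps of bounded type}
\label{sec:bounded}

We use the following standard facts about a transcendental self-map $f$ of $S$, see \cite{Ber93,Bha69,Mar18}. Repelling periodic points are dense in $J(f)$. The forward images of an open set that meets $J(f)$ cover $S$ with at most one exception, so $J(f)$ has no interior unless $J(f)=S$. Sets of bounded height have images of bounded height, so $I(f^n)=I(f)$. The function
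$$
L(s):=\max_{|z|=e^s}\log|f(z)|
$$
is convex, and $L(s)/s\to+\infty$ as $s\to+\infty$. If $S=\CS$, then on each circle $\{|z|=r\}$ of large height $s$ the function $\log|f|$ takes all values in $[-2s,2s]$; see \cite[Lemma 2.1]{Mar18}.

\begin{dfn}[Branches]
A \textit{$c$-branch of length $n$} of $f$ is a holomorphic map $\iota:D\to\C$, defined on a disc, such that $f^n\circ\exp\circ\,\iota=\exp$ and $\ell(f^j(e^{\iota(w)}))\geqslant c$ for all $w\in D$ and $0\leqslant j\leqslant n$.
\end{dfn}

A composition of $c$-branches is a $c$-branch, and a $c$-branch maps points of $\exp^{-1}X_c(f)$ to points of $\exp^{-1}X_c(f)$.

For the rest of this section $f$ has bounded type. We recall the logarithmic change of variable from \cite[Section 2]{EL92} and \cite[Section 3]{FM17}. Let $a_0>0$ be larger than the supremum of the heights of the singular values, and than $\ell(f(0))$ if $S=\C$. Let $H$ be a component of $\{w:\ell(e^w)>a_0\}$, which is a half-plane. Each component of $f^{-1}(\exp H)$, called a \textit{tract}, is a simply connected subset of $\CS$ on which $f$ is a universal covering of $\exp H$. Thus, if $f(e^v)=e^w$ with $w\in H$, there is a holomorphic map $\beta:H\to\C$ such that
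\begin{equation}
\beta(w)=v,\qquad f\circ\exp\circ\,\beta=\exp,\qquad \exp\circ\,\beta \mbox{ is injective}.
\label{eq:beta}
\end{equation}
By Koebe's theorem,
\begin{equation}
|\beta'(w)|\leqslant\frac{4\pi}{\ell(e^w)-a_0},\quad\mbox{ for } w\in H.
\label{eq:EL}
\end{equation}
No circle $\{|z|=r\}$ lies in a tract, so each contains a point where $\ell\circ f\leqslant a_0$. We can therefore fix $a=a(f)\geqslant a_0+400\pi$ with the following property:
\begin{equation}
\begin{array}{c}
\mbox{if } \ell(z)\geqslant a \mbox{ and } a\leqslant\ell(z')\leqslant\ell(z)+1, \mbox{ then}\\
|f(\zeta)|=|z'| \mbox{ for some } \zeta \mbox{ with } |\zeta|=|z|.
\end{array}
\label{eq:circle}
\end{equation}
If $c\geqslant a$, then a $c$-branch $\iota$ of length $n\geqslant1$ is a composition of $n$ maps as in \eqref{eq:beta}. Hence $\exp\circ\,\iota$ is injective and $|\iota'|\leqslant100^{-n}$.

\begin{lem}
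Let $c\geqslant a$.
\begin{enumerate}
\item[i)] If $f^n(e^v)=e^w$, $n\geqslant1$, and $\ell(f^j(e^v))\geqslant c+20$ for $0\leqslant j\leqslant n$, then there is a $c$-branch of length $n$ from $B(w)$ into $D(v,100^{1-n})$ that maps $w$ to $v$.
\item[ii)] If $v$ and $w$ have height at least $c+20$, then for all large $n$ there is a $c$-branch of length $n$ from $B(w)$ into $D(v,4)$. If $v=w$, we can take $n=1$.
\item[iii)] Given $R>20$, both statements hold with $D(w,R)$ in place of $B(w)$, provided that the height of $w$ is large enough in terms of $R$ and $c$.
\end{enumerate}
\label{lem:branches}
\end{lem}
\begin{proof}
For (i), compose the maps \eqref{eq:beta} along the orbit and use \eqref{eq:EL}.

For (ii), suppose first that $\ell(e^w)\leqslant\ell(e^v)+1$. By \eqref{eq:circle} there are $v'$ and $w'$ with $|v'-v|\leqslant\pi$, $|w'-w|\leqslant\pi$ and $f(e^{v'})=e^{w'}$. The map $\beta$ with $\beta(w')=v'$ sends $B(w)$ into $D(v',1/4)\subseteq D(v,4)$. In general, choose points $v=v_0,v_1,\dots,v_n=w$ of height at least $c+20$ whose heights increase by at most $1$ at each step, and compose the resulting branches.

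For (iii), note that by \eqref{eq:EL} the first map $\beta$ to be applied sends $D(w,R)$ onto a set of diameter less than $1/4$ if the height of $w$ is large.
\end{proof}

\begin{lem}
Let $c\geqslant a$ and let $W$ be a neighbourhood of a point $y\in X_{c+20}(f)$.
\begin{enumerate}
\item[i)] If $w$ has height at least $c+20$, then for all large $n$ there is a $c$-branch $\iota$ of length $n$ on $B(w)$ with $\exp\iota(B(w))\subseteq W$.
\item[ii)] The set $W\setminus\{y\}$ contains a repelling periodic point that belongs to $X_c(f)$.
\item[iii)] The set $X_{c+20}(f)$ has no interior.
\end{enumerate}
\label{lem:approx}
\end{lem}
\begin{proof}
Write $y=e^v$. By Lemma \ref{lem:branches} (i), there are $w_1$ of height at least $c+20$ and a $c$-branch $\iota_1:B(w_1)\to D(v,1)$ of positive length with $\exp\iota_1(B(w_1))\subseteq W$. Composing it with a branch $\kappa:B(w)\to D(w_1,4)$ from Lemma \ref{lem:branches} (ii) proves (i).

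If $w=v$, then $\iota_1\circ\kappa$ and $\iota_1\circ(\kappa+2\pi i)$ are contractions of $B(v)$ into $D(v,1)$. Their fixed points are distinct because $\iota_1$ is injective. This gives two repelling periodic points in $W\cap X_c(f)$, and proves (ii).

For (iii), apply (i) to a point $w$ with $\ell(f(e^w))\leqslant a_0$.
\end{proof}

The next lemma is the topological obstruction mentioned in the introduction.

\begin{lem}
Let $\chi:D\to S$ be a non-constant holomorphic map on a disc, and let $E\subseteq D$ be a continuum with $\chi(E)\subseteq X_{a+21}(f)$. Then $E$ does not separate the plane.
\label{lem:noloops}
\end{lem}
\begin{proof}
Suppose that $W$ is a bounded component of $\C\setminus E$, so $\overline W\subseteq D$. For $n\geqslant0$, the connected set $f^n(\chi(E))$ lies in a component $V$ of $\{\ell\circ f>a+20\}$, and $V$ is simply connected. The bounded open set $f^n(\chi(W))$ has its boundary in $V$. Since $\CR\setminus V$ is connected and contains $\infty$, it follows that $f^n(\chi(W))\subseteq V$. Hence the open set $f(\chi(W))$ lies in $X_{a+20}(f)$, contrary to Lemma \ref{lem:approx} (iii).
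\end{proof}

We also need many continua of escaping points. We find them in the fast escaping set, by the argument of \cite{RS05} and \cite[Theorem 1.5]{Mar18}.

\begin{lem}
Let $c\geqslant a$ and let $v$ have height at least $c+20$. Then $D(v,4)$ contains uncountably many disjoint continua $C$ such that $\exp C$ lies in $X_c(f)$ and escapes uniformly.
\label{lem:continua}
\end{lem}
\begin{proof}
Take $s_0\geqslant c+20$ so large that on $[s_0-1,+\infty)$ the function $L(s)-s$ is increasing and greater than $1$. Put $t_0=s_0+1$, $s_{j+1}=L(s_j)$ and $t_{j+1}=L(t_j)$, so that $s_j\to+\infty$ and $t_j\geqslant s_j+1$. Choose $v_j$ with $\re v_j=t_j$ and $\log|f(e^{v_j})|=t_{j+1}$. Choose a logarithm $w_j$ of $f(e^{v_j})$ with $|w_j-v_{j+1}|\leqslant\pi$, and let $\beta_j$ be the map \eqref{eq:beta} with $\beta_j(w_j)=v_j$.

Let $H_j=\{\re w\geqslant s_j\}$. The map $\beta_j$ is a homeomorphism of $H_{j+1}$ onto a closed connected set on which $\log|f\circ\exp|\geqslant L(s_j)$. This set contains $v_j$ and misses the strip $\{s_j-1\leqslant\re w<s_j\}$, so it lies in $H_j$. The two maps $\beta_j^\varepsilon=\beta_j+2\pi i\varepsilon$, $\varepsilon\in\{0,1\}$, have disjoint images by \eqref{eq:beta}, and both send $D(v_{j+1},7)$ into $D(v_j,7)$.

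For $(\varepsilon_j)\in\{0,1\}^\N$, the sets $\beta_0^{\varepsilon_0}\circ\dots\circ\beta_j^{\varepsilon_j}(H_{j+1})\cup\{\infty\}$ are therefore nested continua that meet $D(v_0,7)$. Their intersection joins $\overline{D(v_0,7)}$ to $\infty$, so it contains a continuum in $D(v_0,10)$. On this continuum $\ell\circ f^j\circ\exp\geqslant s_j$ for all $j$, and different sequences give disjoint continua. Finally, map them into $D(v,4)$ by Lemma \ref{lem:branches} (ii).
\end{proof}

\section{Maps close to the identity}
\label{sec:identity}

In this section $f$ and $g$ are maps of bounded type of $S$ and $S'$, and $c\geqslant a(f)$.

\begin{dfn}[Tame map]
A nowhere constant holomorphic map $\chi$ from an open subset of $S$ to $S'$ is \textit{$c$-tame} if the following holds. Whenever a continuum $C\subseteq X_c(f)$ in the domain of $\chi$ escapes uniformly under $f$, some iterate of $g$ maps $\chi(C)$ into $X_{a(g)+21}(g)$.
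\end{dfn}

\begin{thm}
Let $D\subseteq S$ be a disc and let $h_j:D\to S$ be holomorphic maps that converge locally uniformly to the identity. Suppose that one of the following holds:
\begin{enumerate}
\item[a)] $D$ meets $X_{c+20}(f)$, and for each $j$ there is $\chi_j:D\to S'$ such that $\chi_j$ and $\chi_j\circ h_j$ are both $c$-tame;
\item[b)] $D$ meets $J(f)$, $J(f)\neq S$, and $h_j(D\cap J(f))\subseteq J(f)$ for each $j$.
\end{enumerate}
Then $h_j=\id$ for all large $j$.
\label{thm:discrete}
\end{thm}

Fix $w_0$ of height at least $c+20$ and put $B=B(w_0)$. Let $\cS$ be the semigroup of $c$-branches of $f$ of positive length from $B$ into $D(w_0,4)$. It contains a branch $\iota_0$ of length $1$. The Koenigs function $\Phi$ of this contraction maps $B$ conformally onto a domain $\Delta\ni0$, and $\Phi\circ\iota_0=\Phi/\lambda$ with $|\lambda|>1$. In this section we identify $B$ with $\Delta$ by means of the coordinate $t=\Phi(w)$, so that $\iota_0(t)=t/\lambda$. The map $\Psi=\exp\circ\,\Phi^{-1}$ extends to an entire function with $\Psi(\lambda t)=f(\Psi(t))$.

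Our first lemma is a form of Sullivan's dichotomy between linear and non-linear repellers \cite{Sul87}. For related statements about rational maps, see \cite{EvS11,OS26}.

\begin{lem}
The numbers $\lambda^k\iota'(0)$, where $k\in\Z$ and $\iota\in\cS$, are dense in $\CS$.
\label{lem:dense}
\end{lem}
\begin{proof}
Let $\Lambda=\{\iota(0):\iota\in\cS\}$, a relatively compact subset of $\Delta$. We claim that no non-empty relatively open subset of $\Lambda$ lies in a smooth arc. Otherwise $\kappa(\Lambda)$ lies in a compact smooth arc $\gamma$ for some $\kappa\in\cS$, of the form $\iota\circ\iota_0^k$ with $k$ large. Given $R$, Lemma \ref{lem:branches} (iii) provides a $c$-branch $\eta:D(w,R)\to D(w_0,4)$, where $w$ has large height. By Lemma \ref{lem:branches} (ii), every disc of radius $4$ in $D(w,R)$ contains a point that $\eta$ maps to $\Lambda$, and that $\kappa\circ\eta$ therefore maps to $\gamma$. Now translate $w$ to $0$, normalise $\kappa\circ\eta$ by an affine map so that it fixes $0$ with derivative $1$, and let $R\to\infty$. The normalised maps tend to the identity by Koebe's distortion theorem, while the magnified copies of $\gamma$ tend to a subset of a line along a subsequence. This contradiction proves the claim.

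Let $\Gamma$ be the closure in $\CS$ of the set in the statement. For $\iota,\kappa\in\cS$,
$$
\lambda^k(\iota\circ\iota_0^k\circ\kappa)'(0)\to\iota'(0)\kappa'(0)\quad\mbox{ as } k\to\infty.
$$
So $\Gamma/\lambda^\Z$ is a closed subsemigroup of the compact group $\CS/\lambda^\Z$, and hence $\Gamma$ is a group. By the chain rule, $\iota'(\Lambda)\subseteq\Gamma$ for all $\iota\in\cS$.

Suppose that $\Gamma\neq\CS$. Then $\Gamma$ is locally contained in a smooth arc. By the claim, $\iota''$ vanishes on the infinite set $\Lambda$, so every $\iota\in\cS$ is affine. If $\iota$ has length $n$, write $\lambda^n\iota(t)=\alpha t+\tau$. Then $\Psi(\alpha t+\tau)=\Psi(t)$, and applying $f$ gives $\Psi(\alpha t+\lambda\tau)=\Psi(t)$. Thus $(\lambda-1)\tau=(\lambda-1)\lambda^n\iota(0)$ is a period of $\Psi$. The periods of the non-constant entire function $\Psi$ lie on a line through $0$, and multiplication by $\lambda$ maps periods to periods. Since $\Lambda\neq\{0\}$, it follows that $\lambda$ is real and $\Lambda$ lies on that line, contrary to the claim.
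\end{proof}

Let $\cH$ be a family of univalent maps between open subsets of $\Delta$. We call $\cH$ \textit{invariant} if $\kappa^{-1}\circ h\circ\iota$, on the set where it is defined, belongs to $\cH$ for all $h\in\cH$ and $\iota,\kappa\in\cS\cup\{\id\}$. Let $\overline\cH$ consist of the univalent maps between open subsets of $\Delta$ that are uniform limits of maps in $\cH$ on each compact subset of their domain. If $\cH$ is invariant, so is $\overline\cH$. We regard an affine map $A$ as defined on $\Delta\cap A^{-1}(\Delta)$.

The next proof combines Levin's magnification argument \cite{Lev90} with an idea of Furstenberg \cite{Fur67}: a closed set that accumulates at $0$ and is invariant under enough multipliers is everything.

\begin{lem}
Suppose that $\cH$ is invariant and contains maps $h_j\neq\id$ that converge to the identity on a disc about $0$. Then $\overline\cH$ contains every non-constant affine map.
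\label{lem:affine}
\end{lem}
\begin{proof}
We use the following observation three times. Suppose that maps $\tilde h_j\in\overline\cH$ converge near $0$ to a map with derivative $\alpha\neq0$ at $0$, and that $\lambda^{k_j}\tilde h_j(0)\to\tau$, where $k_j\to\infty$. Then, for $k\in\Z$,
\begin{equation}
\lambda^{k_j}\tilde h_j(\lambda^{k-k_j}t)\to\lambda^k\alpha t+\tau
\label{eq:zoom}
\end{equation}
locally uniformly, so this affine map belongs to $\overline\cH$.

We may assume that $h_j(0)\neq0$. Indeed, suppose that $h_j(0)=0$ for all large $j$, and take $\kappa\in\cS$ with $\kappa(0)\neq0$. Since $h_j\neq\id$, there is $k_j\geqslant j$ such that $h_j$ moves $\lambda^{-k_j}\kappa(0)$. The maps $\lambda^{k_j}h_j(\lambda^{-k_j}t)$ tend to the identity and move $\kappa(0)$, so we can replace $h_j$ by their conjugates under $\kappa$.

Choose $k_j$ with $1\leqslant|\lambda^{k_j}h_j(0)|<|\lambda|$, and pass to a subsequence along which $\lambda^{k_j}h_j(0)\to\tau_0\neq0$. Shifting the $k_j$ by a constant, we see from \eqref{eq:zoom} that $\overline\cH$ contains the translation by $\lambda^k\tau_0$ for every $k\in\Z$.

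Next, let $\iota\in\cS$ and put $\tilde h_j=\iota^{-1}\circ(\iota+\lambda^{-j}\tau_0)\in\overline\cH$. These maps tend to the identity, and $\lambda^{j+k}\tilde h_j(0)\to\lambda^k\tau_0/\iota'(0)$. By \eqref{eq:zoom} and Lemma \ref{lem:dense}, $\overline\cH$ contains all translations.

Finally, for $\tau\in\C$ put $\tilde h_j=\iota-\iota(0)+\lambda^{-j}\tau\in\overline\cH$. Then \eqref{eq:zoom} shows that $\overline\cH$ contains $\lambda^k\iota'(0)t+\tau$, and Lemma \ref{lem:dense} completes the proof.
\end{proof}

Let $\mathcal C$ be the family of continua $C\subseteq\Delta$ such that $\Psi(C)$ lies in $X_c(f)$ and escapes uniformly. It is preserved by every $\iota\in\cS$. We say that a univalent map $h$ between open subsets of $\Delta$ \textit{makes a loop} if there are $C_1,\dots,C_4\in\mathcal C$, with $C_3$ and $C_4$ in the domain of $h$, such that
\begin{equation}
C_1\cup C_2\cup h(C_3)\cup h(C_4)
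\label{eq:loop}
\end{equation}
is a continuum that separates the plane.

\begin{lem}
There are a closed disc $K\subseteq\Delta$ and a non-constant affine map $A$ with $A(K)\subseteq\Delta$ such that every univalent map close enough to $A$ on $K$ makes a loop.
\label{lem:loop}
\end{lem}
\begin{proof}
Take $r>0$ with $D(0,3r)\subseteq\Delta$ and let $K=\overline{D(0,r)}$. By Lemma \ref{lem:continua}, followed by an iterate of $\iota_0$, the disc $K$ contains uncountably many disjoint members of $\mathcal C$. We can choose an infinite sequence $(C_n)$ of them that converges in the Hausdorff metric to a set containing two distinct points $y$ and $y'$. Let $\Sigma$ be the open strip of width $|y-y'|/2$ whose central line is the perpendicular bisector of $[y,y']$. We may assume that each $C_n$ meets both components of $\C\setminus\Sigma$.

Choose consecutive points $x_0,\dots,x_M\in D(0,2r)$ on the central line, with $x_0$ and $x_M$ outside $K$ and on opposite sides of it. Let $A_i$ be the affine map that sends $y$ to $x_{i-1}$ and $y'$ to $x_i$. We take the points so close together that $A_i(K)\subseteq\Sigma\cap\Delta$ for all $i$, and we discard the finitely many $C_n$ that contain one of them.

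Each $C_n$ separates $x_0$ from $x_M$ in $\Sigma$, so it separates $x_{i-1}$ from $x_i$ for some $i$. Two of the continua, say $C_1$ and $C_2$, do this for the same $i$. Put $A=A_i$. If $h$ is close to $A$ and $n$ is large, then $h(C_n)$ is a continuum in $\Sigma$ with points close to $x_{i-1}$ and to $x_i$, so it meets both $C_1$ and $C_2$. The continua $C_1\cup h(C_n)$ and $C_2\cup h(C_{n+1})$ then intersect in the disconnected set
$$
\bigl(C_1\cap h(C_{n+1})\bigr)\cup\bigl(C_2\cap h(C_n)\bigr).
$$
By Janiszewski's theorem \cite[\S61]{Kur68}, the union of two plane continua with disconnected intersection separates the plane.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:discrete}]
Suppose that $h_j\neq\id$ for infinitely many $j$.

In case (a), Lemma \ref{lem:approx} (i) gives a $c$-branch $\kappa_0$ on $B$ such that $\pi_0=\exp\circ\,\kappa_0$ maps $B$ conformally into a compact subset of $D$. The maps $h_j^*=\pi_0^{-1}\circ h_j\circ\pi_0$ tend to the identity. If $E$ is a set of the form \eqref{eq:loop} with $h=h_j^*$, then by tameness $g^n\circ\chi_j\circ\pi_0$ maps $E$ into $X_{a(g)+21}(g)$ for large $n$. So, by Lemma \ref{lem:noloops}, $h_j^*$ belongs to the family $\cH$ of maps that make no loop. This family is invariant, because each $\kappa\in\cS$ preserves $\mathcal C$ and sends continua that separate the plane to continua that separate the plane. Now Lemmas \ref{lem:affine} and \ref{lem:loop} contradict each other.

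In case (b), the uncountable set $X_{c+20}(f)$ contains a point that lies in some $f^n(D)$ and is not a critical value of any iterate. We construct $\pi_0$ near this point as before, and compose it with a branch of $f^{-n}$ with values in $D$. Then $h_j^*$ belongs to the invariant family of maps that send points of $\Psi^{-1}(J(f))$ to points of $\Psi^{-1}(J(f))$. This closed set contains $0$. By Lemma \ref{lem:affine}, applied to small translations, it contains a neighbourhood of $0$. Hence $J(f)=S$, a contradiction.
\end{proof}

\section{Slowly escaping orbits}
\label{sec:slow}

An inclusion between escaping sets says nothing about rates of escape. The next lemma, a Baire-type argument, shows that it becomes uniform on some small piece.

\begin{lem}
Let $f$ and $g$ be transcendental self-maps of $S$ and $S'$, let $U\subseteq S$ be open, and let $\varphi:U\to S'$ be continuous with $\varphi(I(f)\cap U)\subseteq I(g)$. Let $Y_0,Y_1,\dots$ be forward invariant under $f$, with some $f^n(U)$ meeting $Y_0$. Let $c_k\to+\infty$, and let $Z_k$ be the set of points of $X_{c_k}(f)$ whose orbit enters $Y_{k+1}$. Then for every $b>0$ there are $k,n,N\geqslant0$ and an open set $V\subseteq U$ such that $f^n(V)$ meets $Y_k$ and
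$$
g^N\bigl(\varphi(V\cap f^{-n}(\overline{Z_k}))\bigr)\subseteq X_b(g).
$$
\label{lem:baire}
\end{lem}
\begin{proof}
Suppose not. We construct open sets $V_k$ and integers $n_k$ such that $f^{n_k}(V_k)$ meets $Y_k$, starting with $V_0=U$. Given $V_k$ and $n_k$, there are $z\in V_k$ and $j\geqslant k$ with $f^{n_k}(z)\in\overline{Z_k}$ and $\ell(g^j(\varphi(z)))<b$. Since $f^{n_k}$ is open, we may assume that $f^{n_k}(z)\in Z_k$. Choose $n_{k+1}>n_k$ with $f^{n_{k+1}}(z)\in Y_{k+1}$. Let $V_{k+1}$ be a disc about $z$, with closure in $V_k$, on which
$$
\ell\circ g^j\circ\varphi<b\qquad\mbox{and}\qquad\ell\circ f^n>c_k-1\ \mbox{ for } n_k\leqslant n\leqslant n_{k+1}.
$$
A point of $\bigcap_kV_k$ belongs to $I(f)\cap U$, but its image under $\varphi$ is not in $I(g)$.
\end{proof}

\begin{lem}
Under the hypotheses of Theorem \ref{thm:local}, for every $b>0$ there are $c\geqslant a(f)$, $n,N\geqslant0$ and an open set $V\subseteq U$ such that
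\begin{equation}
f^n(V)\cap X_{c+60}(f)\neq\emptyset,\qquad g^N\bigl(\varphi(V\cap f^{-n}(X_c(f)))\bigr)\subseteq X_b(g).
\label{eq:control}
\end{equation}
\label{lem:control}
\end{lem}
\begin{proof}
Put $c_k=a(f)+k$ and $Y_k=X_{c_k+80}(f)$. The set $U$ contains an escaping point, whose orbit enters every $Y_k$. By Lemma \ref{lem:approx} (i), $\overline{Z_k}\supseteq X_{c_k+20}(f)$. Now apply Lemma \ref{lem:baire} and take $c=c_k+20$.
\end{proof}

To use Lemma \ref{lem:baire} for a map that need not have bounded type, we need a chain of repelling cycles. We use the Ahlfors islands theorem in the following form, see \cite{Ber00}. Given three bounded Jordan domains with disjoint closures, the holomorphic functions on a disc that map no subdomain conformally onto one of them form a normal family.

\begin{lem}
Let $g$ be a transcendental self-map of $S$ such that $I(g)$ has no interior. Then there are distinct repelling cycles $Y_k$ and numbers $c_k\to+\infty$ such that each point of $Y_k$ is a limit of points of $X_{c_k}(g)$ whose orbit enters $Y_{k+1}$.
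\label{lem:cycles}
\end{lem}
\begin{proof}
Here branches and the function $L$ refer to $g$. We say that $v$ is \textit{$c$-linked} to $w$ if there is a $c$-branch of positive length from $B(w)$ into $D(v,10)$. This relation is transitive.

\textit{Step 1: going up.} As in \cite{Ere89}, we use Wiman--Valiron theory \cite{Hay74}. There are points $z_r$ with $|z_r|=r$ and $|g(z_r)|\geqslant r^2$, and numbers $\nu_r\to\infty$, such that
$$
g(z_re^{\zeta/\nu_r})/g(z_r)\to e^\zeta
$$
locally uniformly as $r\to\infty$ outside a set of finite logarithmic measure. If $S=\CS$, this follows by writing $g(z)=z^n\exp(g_1(z)+g_2(1/z))$, with $g_1,g_2$ entire, and applying the theory to $\exp g_1$.

So, whenever $\re v$ is large, there are $v^+$ with $\re v^+\geqslant\re v+200$ and a holomorphic map $\beta:D(v^+,200)\to D(v,10)$ such that $g\circ\exp\circ\,\beta=\exp$ and $\exp\circ\,\beta$ is injective. In particular, $v$ is $c$-linked to $v^+$, where $c=\re v-10$.

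\textit{Step 2: coming down.} Fix such a $v$. We claim that every $w$ with large enough real part is $c$-linked to $v^+$. The Jordan domains
$$
W_j=\exp\beta\bigl(B(v^+)+20\pi ij\bigr),\quad j=0,1,2,
$$
have disjoint closures. Choose $w'\in D(w,1)$ with $e^{w'}\notin I(g)$, and put $s=\re w'$. There is a point within distance $\pi$ of $w'$ at which $\log|g\circ\exp|=L(s)$.

Suppose first that $|g\circ\exp|\leqslant1$ somewhere in $D(w',8)$. No sequence of such functions $\zeta\mapsto g(e^{w'+\zeta})$ with $s\to\infty$ is normal in $D(0,9)$. Hence, for large $s$, $g\circ\exp$ maps a subdomain of $D(w',9)$ conformally onto some $W_j$. This gives a $c$-branch of length $2$ from $B(v^+)$ into $D(w',9)$.

Otherwise $Q=\log(g\circ\exp)$ is holomorphic with positive real part in $D(w',8)$. By Harnack's inequality, $\re Q(w')\geqslant L(s)/3>s+1$. Since $L(s+1)-L(s)\to\infty$, no sequence of functions $\zeta\mapsto Q(w'+\zeta)-Q(w')$ with $s\to\infty$ is normal in $D(0,8)$. We apply the islands theorem to the discs $B(20\pi ij)$, $j=0,1,2$. For large $s$ it gives a $c$-branch of length $1$ from $B(Q(w'))$ into $D(w',8)$. We then repeat the argument with $Q(w')$ in place of $w'$. Since $e^{w'}$ does not escape, the first case occurs after finitely many steps, and the claim follows.

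\textit{Step 3: the cycles.} Take $\re v_0$ large, and put $v_{k+1}=v_k^+$ and $c_{k+1}=\re v_k-10$. By Steps 1 and 2, for $k\geqslant1$ the point $v_k$ is $c_k$-linked to every $v_m$ with $m>k$, and hence to itself. The resulting branch $\iota_k:B(v_k)\to D(v_k,10)$ has a fixed point $w_k$ that attracts all of $B(v_k)$. Then $e^{w_k}$ belongs to a repelling cycle $Y_k\subseteq X_{c_k}(g)$. If $m>k$ and $\kappa$ links $v_k$ to $v_m$, then the points $\exp\iota_k^j(\kappa(w_m))$ lie in $X_{c_k}(g)$, their orbits enter $Y_m$, and they tend to $e^{w_k}$ as $j\to\infty$. Their iterates approximate the other points of $Y_k$. It remains to pass to a subsequence of distinct cycles.
\end{proof}

\section{Proof of Theorem \ref{thm:local}}
\label{sec:local}

We first describe what happens when a map is magnified at a repelling fixed point. In the non-escaping case this is the argument of \cite{LP97}.

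\begin{lem}
Let $g$ have bounded type. Let $\theta$ and $\psi$ be conformal near a point $x$, with $\theta(x)=x$ and $|\theta'(x)|>1$. Suppose that $y=\psi(x)$ lies in $X_{a(g)+20}(g)$, or that $g$ is hyperbolic and $y\in J(g)\setminus I(g)$. For $n,k\geqslant0$ put
$$
\chi_{n,k}=g^n\circ\psi\circ\theta^{-k},
$$
which is defined on a fixed disc about $x$. Then one of the following holds:
\begin{enumerate}
\item[A)] $g^m\circ\psi\circ\theta^k=g^{m+m'}\circ\psi$ near $x$, for some $m\geqslant0$ and $k,m'\geqslant1$;
\item[B)] there are holomorphic maps $h_j\neq\id$ that converge to the identity on a disc about $x$, each of which satisfies an equation $\chi_{n,k}\circ h_j=\chi_{n',k'}$.
\end{enumerate}
\label{lem:magnify}
\end{lem}
\begin{proof}
We use a coordinate in which $x=0$ and $\theta(t)=\mu t$, and write $y_n=g^n(y)$.

Suppose first that $y\notin I(g)$, so that a subsequence $y_{n_j}$ converges to a point $y_*$ of the surface. There is a disc $W$ about $y_*$ on which, for large $j$, we have branches $\eta_j$ of $g^{-n_j}$ with $\eta_j(y_{n_j})=y$ and $\operatorname{diam}\eta_j(W)\to0$. If $y\in X_{a(g)+20}(g)$, this follows from Lemma \ref{lem:branches} (i). In the hyperbolic case the branches exist on any disc that misses the singular orbits. They shrink by Koebe's theorem, because no subsequence of iterates is bounded near a point of $J(g)$.

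Put $M_j=\mu^{k_j}\,\psi^{-1}\circ\eta_j$, where $k_j\to\infty$ is chosen so that $1\leqslant|M_j'(y_{n_j})|<|\mu|$. These maps are univalent, and $\chi_{n_j,k_j}\circ M_j=\id$. After passing to a subsequence, $k_j$ is strictly increasing and $M_j$ converges to a univalent map that vanishes at $y_*$. Then $h_j=M_j\circ M_{j+1}^{-1}$ tends to the identity near $0$, and $\chi_{n_j,k_j}\circ h_j=\chi_{n_{j+1},k_{j+1}}$. If some $h_j$ is the identity we obtain (A), and otherwise (B).

Now suppose that $y\in I(g)$, and write $y_n=e^{w_n}$. By Lemma \ref{lem:branches} (i) and (iii), there are $\rho_n\to\infty$ and branches $\iota_n$ of length $n$ on $D(w_n,\rho_n^2)$, with $\exp\iota_n(w_n)=y$, whose images have diameters tending to $0$. Put
$$
M_n(\zeta)=\mu^{k_n}\psi^{-1}\bigl(\exp\iota_n(w_n+\rho_n\zeta)\bigr),\quad|\zeta|<\rho_n,
$$
where $k_n\to\infty$ is chosen so that $1\leqslant|M_n'(0)|<|\mu|$. A subsequence of these univalent maps converges to a non-constant linear map. Along it, $h_n=M_n\circ(M_n^{-1}+2\pi i/\rho_n)$ tends to the identity, and $h_n\neq\id$. Since $\chi_{n,k_n}(M_n(\zeta))=\exp(w_n+\rho_n\zeta)$, we have $\chi_{n,k_n}\circ h_n=\chi_{n,k_n}$. So (B) holds.
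\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local} (i)]
Put $b=a(g)+21$ and take $c,n,N,V$ as in \eqref{eq:control}. By Lemma \ref{lem:approx} (ii), the points $x\in V$ for which $p=f^n(x)$ is a repelling periodic point in $X_{c+40}(f)$ accumulate in $V$. Choose one that is not a critical point of $f^n$ or of $g^N\circ\varphi$. Then $g^N\circ\varphi=\psi\circ f^n$ near $x$, where $\psi$ is conformal near $p$, and
\begin{equation}
\psi(z)\in X_b(g)\quad\mbox{ for all } z\in X_c(f) \mbox{ near } p.
\label{eq:psi}
\end{equation}
Let $\theta$ be an iterate of $f$ that fixes $p$. Its local inverse preserves $X_c(f)$ near $p$, since the cycle of $p$ has height greater than $c$. Hence all the maps $\chi_{n,k}$ of Lemma \ref{lem:magnify} are $c$-tame on a fixed disc about $p$. Theorem \ref{thm:discrete} (a) excludes alternative (B), so (A) holds. We replace $\psi$ by $g^m\circ\psi$ and $N$ by $N+m$. The new $\psi$ is conformal, because $X_b(g)$ contains no critical points of $g$, and it still satisfies \eqref{eq:psi}. This proves (i).
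\end{proof}

To pass from a local equation to a global one we use Iversen's theorem, see for example \cite{BE08}. It states that a branch of the inverse of an entire function, defined near the initial point of a path, can be continued along some path that has the same initial point and is as close as we like to the given one. Composing with $\exp$ shows that it also applies to self-maps of $\CS$.

\begin{proof}[Proof of Theorem \ref{thm:local} (ii)]
We keep the notation of part (i). Our aim is to obtain \eqref{eq:control} with $n=0$, on some open set $V\subseteq S$.

Let $\Psi:\C\to S$ be the linearising map of $f^r$ at $p$, so that $\Psi(0)=p$, $\Psi'(0)\neq0$ and $\Psi(\mu t)=f^r(\Psi(t))$. By (i), $\psi\circ\Psi$ extends to a holomorphic map $\Theta:\C\to S'$ with $\Theta(\mu t)=g^s(\Theta(t))$. Choose $c'$ so large that
\begin{equation}
\ell(f^n(z))\geqslant c'-1\quad\mbox{ implies }\quad\ell(f^j(z))\geqslant c+60 \mbox{ for } 0\leqslant j\leqslant n.
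\label{eq:prefix}
\end{equation}
By Lemma \ref{lem:approx} (i), there is $t_0$ close to $0$ such that $\Psi(t_0)\in X_{c+20}(f)$ and $\Psi(\mu^kt_0)\in X_{c'}(f)$ for some $k$. Put $t_1=\mu^kt_0$. Then $\Psi'(t_1)\neq0$, since $X_c(f)$ contains no critical points. If $t$ is near $t_1$ and $\Psi(t)\in X_c(f)$, then also $\Psi(\mu^{-k}t)\in X_c(f)$. So, by \eqref{eq:psi},
\begin{equation}
\Theta(t)\in X_b(g)\quad\mbox{ for all } t \mbox{ near } t_1 \mbox{ with } \Psi(t)\in X_c(f).
\label{eq:t1}
\end{equation}

Near $0$ there is a holomorphic function $z(t)$ with $z(0)=x$ and
\begin{equation}
f^n(z(t))=\Psi(t),\qquad g^N(\varphi(z(t)))=\Theta(t).
\label{eq:continue}
\end{equation}
Join $0$ to $t_1$ by a path that avoids the critical points of $\Psi$. Apply Iversen's theorem to $f^n$ along the image of this path, and lift the perturbed path by $\Psi$. This continues $z(t)$ to points arbitrarily close to $t_1$. By \eqref{eq:prefix} and Lemma \ref{lem:branches} (i), every branch of $f^{-n}$ at a point close to $\Psi(t_1)$ extends to a fixed disc about $\Psi(t_1)$. Hence $z(t)$ can be continued to $t_1$. It is conformal there, and \eqref{eq:continue} still holds.

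Let $V$ be a small neighbourhood of $z(t_1)$. By \eqref{eq:prefix}, $z(t_1)\in X_{c+60}(f)$. By \eqref{eq:t1} and \eqref{eq:continue}, $g^N\circ\varphi$ maps $V\cap X_c(f)$ into $X_b(g)$. This is \eqref{eq:control} with $n=0$. The proof of (i) now gives new integers $N,r,s$ such that $u=g^N\circ\varphi$ satisfies $u\circ f^r=g^s\circ u$ on an open set, and hence on $S$.

We finish by proving a stronger form of the last assertion: for $E\subseteq S$,
\begin{equation}
E \mbox{ escapes uniformly under } f\ \Longleftrightarrow\ \varphi(E) \mbox{ escapes uniformly under } g.
\label{eq:uniform}
\end{equation}
The implication from right to left follows from $g^{sk}\circ u=u\circ f^{rk}$, because $u$ and $f$ map sets of bounded height to sets of bounded height.

For the converse, let $b>0$ be arbitrary and apply Lemma \ref{lem:control} to $u$, obtaining new $c,n,N,V$. Let $y\in X_{c+20}(f)$. By Lemma \ref{lem:approx} (i), for all large $k$ there is $z\in V$ with $f^n(z)\in X_c(f)$ and $f^{rk}(z)=y$. If also $sk\geqslant N$, then $u(y)=g^{sk}(u(z))\in X_b(g)$. Thus $u(X_{c+20}(f))\subseteq X_b(g)$. If $E$ escapes uniformly, it follows that $g^{sk}(u(E))=u(f^{rk}(E))\subseteq X_b(g)$ for large $k$, as required.
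\end{proof}

\section{Maps with the same escaping set or Julia set}
\label{sec:global}

We will use two elementary remarks. If $F\circ G=F\circ F$, then by induction
\begin{equation}
F\circ G^k=F^{k+1}\quad\mbox{ and }\quad F^k\circ G^k=F^{2k},\quad\mbox{ for } k\geqslant1.
\label{eq:iterate}
\end{equation}
In particular, $I(F)\subseteq I(G)$. Also, if
\begin{equation}
f^m\circ g^k=f^{m+m'}\quad\mbox{ for some } m\geqslant0 \mbox{ and } k,m'\geqslant1,
\label{eq:weak}
\end{equation}
then $f^m\circ g^{kj}=f^{m+m'j}$ for all $j\geqslant1$. Hence $F=f^{m'j}$ and $G=g^{kj}$ satisfy $F\circ G=F\circ F$ as soon as $m'j\geqslant m$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{eq:iterate} and symmetry, (c) implies (a), and clearly (a) implies (b). Assume (b).

\textit{Step 1: $g$ is a symmetry of $I(f)$.} Taking boundaries gives $J(f)\cap U=J(g)\cap U$. After replacing $g$ by an iterate, we may assume that it fixes a point of this set. If $U'\subseteq U$ is a disc about that point with $g(U')\subseteq U$, then $g(I(f)\cap U')\subseteq I(f)$. So Theorem \ref{thm:local} (ii) applies with $\varphi=g$ and with $f$ as both dynamical systems. Therefore $g^{-1}(I(f))=I(f)$ and, by \eqref{eq:uniform},
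\begin{equation}
E \mbox{ escapes uniformly under } f\ \Longleftrightarrow\ g(E) \mbox{ escapes uniformly under } f.
\label{eq:guniform}
\end{equation}

\textit{Step 2: a local equation.} The set $I(f)$ has no interior, because $I(f)\subseteq J(f)=\partial I(f)$. The images $g^n(U)$ have dense union, so $I(g)$ has no interior either. Take cycles $Y_k$ of $g$ as in Lemma \ref{lem:cycles}. Omitting the first one if necessary, some $g^n(U)$ meets $Y_0$.

We apply Lemma \ref{lem:baire} with the roles of $f$ and $g$ exchanged, $\varphi=\id$ and $b=a(f)+20$. The set $Z_k$ is disjoint from $Y_k$ and accumulates at each of its points. So there are $N\geqslant0$ and infinitely many points $x$, accumulating in $U$, such that $f^N(x)\in X_b(f)$ and the $g$-orbit of $x$ lands on a repelling cycle. Choose such an $x$ at which $\psi=f^N$ is conformal, and let $g^n(x)$, $n\geqslant1$, be a repelling periodic point of period $d$. In suitable local coordinates $g^n$ is a power map. By extracting a root we obtain a conformal germ $\theta$, with a repelling fixed point at $x$, such that
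\begin{equation}
g^n\circ\theta=g^{n+d}.
\label{eq:theta}
\end{equation}
By \eqref{eq:guniform}, both $\theta$ and $\theta^{-1}$ preserve uniform escape under $f$.

Apply Lemma \ref{lem:magnify} to $f$, $\theta$ and $\psi$. In alternative (B), the maps $h_j$ would also preserve uniform escape under $f$. The maps $\psi\circ h_j\circ\psi^{-1}$ would then contradict Theorem \ref{thm:discrete} (a), with $f$ as both dynamical systems, $c=a(f)$ and $\chi_j=\id$. So (A) holds, and
\begin{equation}
f^m\circ\theta^k=f^{m+m'}\quad\mbox{ near } x,
\label{eq:local}
\end{equation}
for some $m\geqslant0$ and $k,m'\geqslant1$.

\textit{Step 3: the first equation.} By Theorem \ref{thm:local} (ii), applied to $\varphi=g^n$, some map $u=f^{N'}\circ g^n$ satisfies $u\circ f^r=f^s\circ u$ with $r,s\geqslant1$. In \eqref{eq:local} we may increase $m$, and multiply $k$ and $m'$ by a common factor, so that $m=rj$ and $m'=rj'$. Composing \eqref{eq:local} with $u$ and using \eqref{eq:theta}, we get
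$$
f^{sj+N'}\circ g^{dk}\circ g^n=f^{sj+N'+sj'}\circ g^n\quad\mbox{ near } x.
$$
Since $g^n$ is open, this is an equation of the form \eqref{eq:weak} on $S$. Hence $F\circ G=F\circ F$ for some iterates $F$ of $f$ and $G$ of $g$.

\textit{Step 4: the second equation.} Let $p\in U$ be a repelling periodic point of $f$. By \eqref{eq:iterate} we may assume that $F(p)=p$, and then the $G$-orbit of $p$ lies in the closed discrete set $F^{-1}(p)$. Since $p\notin I(g)$, there are $k<l$ with $G^k(p)=G^l(p)=:y$. The map $F\circ G^k=F^{k+1}$ is conformal at $p$, so $F$ is conformal at $y$. Both $G^l$ and $G^k\circ F^{l-k}$ send $p$ to $y$, and
$$
F\circ G^l=F^{l+1}=F\circ G^k\circ F^{l-k}.
$$
Therefore $G^k\circ F^{l-k}=G^l$. If $j\geqslant k$ is a positive multiple of $l-k$, it follows that $G^j\circ F^j=G^{2j}$. Together with \eqref{eq:iterate}, this shows that $F^j$ and $G^j$ satisfy \eqref{eq:LP}.
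\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:julia}]
Let $x\in U$ be a repelling periodic point of $g$, and let $\theta$ be an iterate of $g$ that fixes it. Near $x$, both $\theta$ and $\theta^{-1}$ preserve $J(f)$. As $f$ is hyperbolic, it has bounded type, $J(f)\neq S$, and $J(f)$ contains no critical points. If $x\in I(f)$, let $\psi$ be an iterate of $f$ with $\psi(x)\in X_{a(f)+20}(f)$. Otherwise let $\psi=\id$.

Apply Lemma \ref{lem:magnify} to $f$, $\theta$ and $\psi$. The maps $h_j$ in alternative (B) would preserve $J(f)$, contrary to Theorem \ref{thm:discrete} (b). So (A) holds, and by the identity theorem it is an equation of the form \eqref{eq:weak}. Hence $F\circ G=F\circ F$ for some iterates, and in particular $I(f)\subseteq I(g)$. If $g$ has bounded type, then $I(f)=I(g)$ by Theorem \ref{thm:local} (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:exp}]
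If $g^n=f^m+2\pi ik$, then $f^m$ and $g^n$ satisfy \eqref{eq:LP}, so the escaping sets agree, and hence so do the Julia sets. Conversely, Theorem \ref{thm:main} or Theorem \ref{thm:julia} gives $m\geqslant1$ and an iterate $G$ of $g$ such that $f^j\circ G=f^{m+j}$ holds for $j=m$. If it holds for some $j\geqslant1$, then $f^{j-1}\circ G=f^{m+j-1}+2\pi ik$ for some $k\in\Z$. When $j\geqslant2$, this function omits both $0$ and $2\pi ik$, so $k=0$ by Picard's theorem. Descending to $j=1$, we obtain $G=f^m+2\pi ik$.
\end{proof}

\end{document}
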